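\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\defn}[1]{\emph{\textbf{#1}}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Greedy Sequential Maximal Independent Set and Matching\\
are Parallel at Every Vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The greedy algorithm for maximal independent set (MIS) can be run in parallel by accepting, in each step, every vertex that precedes all of its remaining neighbors. For a random order on a graph with $n$ vertices and maximum degree $\Delta$, Blelloch, Fineman and Shun bounded the number of steps by $O(\log\Delta\log n)$. Fischer and Noever improved this to $O(\log n)$.

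We show that in every graph, every vertex survives $k$ steps with probability at most $(C\ln\Delta/k)^{2k}$, and that this is optimal up to the absolute constant $C$. As a result, the worst-case number of steps is $\Theta\big(\log n/\log(2+\log n/\log\Delta)\big)$ for all $n$ and $\Delta$. When $\Delta=n^{o(1)}$ we also determine the leading constant. The same analysis shows that the recursive greedy algorithm makes $\Delta^{O(1)}$ calls in expectation from every starting vertex, which was known only for trees. All of the results hold for maximal matching as well.
\end{abstract}

\centerline{{\bf Keywords}: Parallel algorithms, local algorithms, maximal independent set, maximal matching}

\section{Introduction}

A \defn{maximal independent set} (MIS) of a graph is a set of pairwise nonadjacent vertices to which no further vertex can be added. The greedy algorithm finds one by scanning the vertices in some order and accepting each vertex that has no accepted neighbor. Its parallel version accepts all local minima of the order at once, deletes them and their neighbors, and repeats. Unlike Luby's algorithm~\cite{Luby}, it keeps one order throughout, and so it returns the same set as the sequential scan. The number of steps it takes is the \defn{dependence length}.

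For a uniformly random order, the dependence length was first studied on random graphs~\cite{CRT,CF,CFK}. Blelloch, Fineman and Shun~\cite{BFS} (BFS) proved that it is $O(\log\Delta\log n)$ with high probability on every graph with $n$ vertices and maximum degree $\Delta$. Fischer and Noever~\cite{FN} (FN) proved a bound of $O(\log n)$, which is tight if the degree is unrestricted. These results leave open the true dependence on $\Delta$. They also do not say whether a given vertex finishes in a time that depends only logarithmically on $\Delta$ and not at all on $n$. Ghaffari~\cite{Gha16} designed a different MIS algorithm with such a guarantee. For the greedy algorithm, the only bound independent of $n$ that we know of is linear in $\Delta$ and comes from counting increasing paths.

In this paper we settle both questions. We show that for every graph, every vertex $v$ and every $k\ge1$,
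\[
\Pr[v\text{ survives $k$ steps}]\le\left(\frac{C\ln\Delta}{k}\right)^{2k},
\]
where $C$ is an absolute constant (Theorem~\ref{thm:main}). For every $\Delta$ and every $k\ge\ln\Delta$, some graph attains this bound with a smaller constant. In particular, each vertex is decided within $O(\log\Delta+\log(1/\varepsilon))$ steps with probability $1-\varepsilon$. It also follows that the worst-case dependence length is
\[
\Theta\!\left(\frac{\log n}{\log(2+\log n/\log\Delta)}\right)\quad\text{for all }2\le\Delta\le n,
\qquad\text{and}\qquad
\Big(\frac12+o(1)\Big)\frac{\ln n}{\ln(\ln n/\ln\Delta)}\quad\text{for }\Delta=n^{o(1)}.
\]
Thus the dependence length is $o(\log n)$ whenever $\Delta=n^{o(1)}$. It is $O(\log n/\log\log n)$ even for degrees as large as $2^{(\log n)^{0.99}}$.

The analysis also applies to the local version of the algorithm, which decides a single vertex by recursing on its earlier neighbors in order and stopping at the first one in the MIS. Nguyen and Onak~\cite{NO} bounded the expected number of calls by $2^{O(\Delta)}$ and suggested that the truth may be quasi-polynomial. Yoshida, Yamamoto and Ito~\cite{YYI} proved a bound of $O(\Delta)$ for a \emph{random} starting vertex (see also~\cite{DMM}). A worst-case vertex can need $\Delta^{2-o(1)}$ calls~\cite{KMNT}. Dalirrooyfard, Makarychev, Mitrovi\'c and Ramachandran~\cite{DMMR} recently proved a bound of $\Delta^{O(1)}$ for every vertex of a tree. We prove it for every vertex of every graph (Theorem~\ref{thm:query}). Previously, a polynomial bound for general graphs was available through a different algorithm~\cite{Gha22}. We also sharpen the $O(\log n)$ bound on the recursion depth, due to Mitrovi\'c and Sheu~\cite{MS}, to a bound that is tight for all $n$ and $\Delta$.

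Our proof builds on several earlier ideas. The tradeoff between the degree of a vertex and its chance of survival appears in BFS, and dependency paths are due to FN. Geometrically growing intervals of ranks are used in~\cite{BFS,FN,DMMR}. The last of these papers also gains a factorial from the order within each interval and lowers its thresholds adaptively, as we do. Counting paths by modifying the order along them goes back to~\cite{YYI}.

The main difficulty in a graph with cycles is that the early part of a path can influence, by some other route, whether its later part survives. We handle this by erasing the path. We show that the start of the erased path still lies in a small set, the \emph{cone} of $v$, and that the path can be recovered from its start with few choices.

A \defn{maximal matching} (MM) is an MIS of the line graph, so our upper bounds carry over to greedy matching. We prove the lower bounds for matching, and they then hold for both problems.

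\section{Notation and Preliminaries}

Throughout, $G=(V,E)$ has $n$ vertices and maximum degree at most $\Delta$, where $\Delta\ge2$. We write $N[u]$ for $u$ together with its neighbors, and $N[S]=\bigcup_{u\in S}N[u]$. A set of vertices is \defn{connected} if it induces a connected subgraph. The order $\pi$ on $V$ is uniformly random, and $M$ is the MIS that the sequential greedy algorithm returns for $\pi$. The \defn{inhibitor} of a vertex $b\notin M$ is its earliest neighbor in $M$, and it always precedes $b$. All constants are absolute unless stated otherwise, and we make no attempt to optimize them. ``With high probability'' (w.h.p.) means with probability at least $1-n^{-c}$ for any fixed $c$, which may affect the constants in the $O$-notation.

We use one standard fact about Poisson processes, the multivariate \defn{Mecke formula}~\cite[Chapter~4]{LP}. Let $\Pi$ be a Poisson process whose intensity measure $\nu$ is finite and has no atoms. Then for every nonnegative measurable function $f$,
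\begin{equation}\label{eq:mecke}
\E\sum_{F\subseteq\Pi}f(F,\Pi\setminus F)=\sum_{s\ge0}\frac1{s!}\int\E f(\{z_1,\dots,z_s\},\Pi)\,d\nu(z_1)\cdots d\nu(z_s).
\end{equation}

\section{Maximal independent set}

Algorithm~\ref{alg:parallel} is the parallel greedy algorithm of BFS. The vertices it accepts are exactly those of $M$. We call one iteration of its loop a \defn{step}, and write $D(v)$ for the step in which $v$ is deleted. The dependence length is $\max_vD(v)$.

\begin{algorithm}
\caption{Parallel greedy MIS}\label{alg:parallel}
\begin{algorithmic}[1]
\While{some vertex remains}
\State accept every remaining vertex that precedes all of its remaining neighbors in $\pi$
\State delete the accepted vertices and their neighbors
\EndWhile
\end{algorithmic}
\end{algorithm}

\paragraph{Chains.}
A \defn{$k$-skeleton} is a sequence $X=(a_1,b_1,\dots,a_k,b_k)$ of distinct vertices such that
\begin{itemize}
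\item $b_p$ is adjacent to $a_p$, and to none of $a_1,\dots,a_{p-1}$;
\item for $p>1$, the vertex $b_{p-1}$ is adjacent to $a_p$ or to $b_p$.
\end{itemize}
It \defn{ends} at $b_k$. It is \defn{direct} if $b_{p-1}$ is adjacent to $a_p$ for every $p>1$. These notions do not involve $\pi$. A skeleton is a \defn{$k$-chain} if it is increasing in $\pi$ and each $a_p$ is the inhibitor of $b_p$. Note that these two conditions already imply the first item above. Direct chains are essentially the dependency paths of FN. We need general chains only in Section~\ref{sec:query}.

\begin{lemma}\label{lem:chain}
If $D(v)>k\ge1$, then some direct $k$-chain ends within distance $2$ of $v$.
\end{lemma}
\begin{proof}
We show by induction that if $a\in M$ and $D(a)>k$, then a direct $k$-chain ends at an earlier neighbor of $a$. Since $a$ is not accepted in step $k$, it has an earlier neighbor $b$ that is present at the start of that step. The inhibitor $a'$ of $b$ then has $D(a')>k-1$. If $k=1$, take the chain $(a',b)$. Otherwise append $(a',b)$ to the chain for $a'$. To finish, apply this to $v$ if $v\in M$, and to the inhibitor of $v$ otherwise.
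\end{proof}

For the rest of this section we fix a vertex $v$ and count the chains that end at $v$.

\subsubsection*{Analysis via Poisson clocks}

Set
\[
\eta=\frac1{400},\qquad J=\left\lceil\frac{\ln\Delta}{\ln(1+\eta)}\right\rceil,\qquad t_i=(1+\eta)^{i-J}\quad\text{for all integers }i\le J.
\]
Thus $J=\Theta(\log\Delta)$, $t_0\le1/\Delta$ and $t_J=1$. For $i<J$, the \defn{window} $I_i=(t_i,t_{i+1}]$ has length $\eta t_i$. We also put $I_J=(1,\infty)$. Negative indices are allowed.

Let each vertex \defn{ring} at the times of an independent Poisson process of rate $1$ on $(t_0,\infty)$. Ordering the vertices by their first rings gives a uniformly random $\pi$. Let $\Pi\subseteq V\times(t_0,1]$ be the set of rings up to time $1$. We ignore events of probability zero, such as ties.

Any finite set $\omega\subseteq V\times(t_0,1]$ of rings with distinct times defines a greedy process. Initially all vertices are \defn{alive}. When a live vertex $y$ rings, the ring is \defn{active}, and all of $N[y]$ is dead from that moment on. Other rings have no effect. Let $A_i(\omega)$ be the set of vertices alive at time $t_i$, so that $A_i(\omega)=V$ for $i\le0$. The active rings of $\Pi$ are exactly the first rings of vertices of $M$ that occur by time $1$.

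\subsubsection*{Counting connected sets that stay alive}

The degrees of the live graph at time $t$ can be much larger than $1/t$. The next lemma says that, for the purpose of counting connected sets, the live graph nevertheless behaves like a graph of degree $O(1/t)$.

\begin{lemma}\label{lem:animals}
Let $s\ge1$ and $0<t\le1$. The expected number of connected sets of $s+1$ vertices that contain $v$ and are entirely alive in $\Pi$ at time $t$ is at most $(11/t)^s$.
\end{lemma}
\begin{proof}
Let $Z=Z(t)$ be the number of such sets. For each such set $S$, let $c(S)\ge s$ be the number of live vertices in $N[S]\setminus\{v\}$. When $Z>0$, let $\bar c$ be the average of $c(S)$.

We use the classical percolation argument for counting lattice animals (see~\cite{Grimmett}). Keep each live vertex other than $v$ independently with probability $\alpha$. Then $S$ is the component of $v$ with probability $\alpha^s(1-\alpha)^{c(S)-s}$. These events are disjoint, so $Z\alpha^s(1-\alpha)^{\bar c-s}\le1$ by convexity. Taking $\alpha=s/\bar c$ gives
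\begin{equation}\label{eq:animals}
Z\le(e\bar c/s)^s .
\end{equation}
Since $\bar c\le(s+1)\Delta\le2s\Delta$, we get $Z\le(2e\Delta)^s$. This proves the lemma for $t\le2/\Delta$.

After time $t_0$, each counted set $S$ is destroyed at rate at least $c(S)$, and no set is ever created. By~\eqref{eq:animals} and Jensen's inequality, $z(t)=\E Z(t)$ satisfies
\[
z'\le-\frac se\,\E\big[Z^{1+1/s}\big]\le-\frac se\,z^{1+1/s}.
\]
Hence $(z^{-1/s})'\ge1/e$ as long as $z>0$, and so $z(t)\le(e/(t-t_0))^s$. For $t>2/\Delta\ge2t_0$ this is at most $(2e/t)^s$.
\end{proof}

\subsubsection*{Bounding the size of the cone}

Let $\Xi$ be an independent Poisson process on $V\times(0,1]$, of rate $q\le\eta$ at each vertex. We call its points \defn{marks}. They have no effect on the greedy process. Let $\rho(y)$ be the first time at which $y$ has a ring of $\Pi$ or a mark, and let $\rho(y)=\infty$ if there is none. The \defn{cone} of $v$ is the smallest family of sets $U_i$, for $i<J$, such that
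\begin{itemize}
\item[(U1)] if $v\in A_i(\Pi)$, then $v\in U_i$;
\item[(U2)] if $i\le h$, $u\in U_h$, $y\in N[u]\cap A_i(\Pi)$ and $\rho(y)\le t_{h+1}$, then $y\in U_i$.
\end{itemize}
The rules give $U_h\subseteq U_i\subseteq A_i(\Pi)$ for $i\le h$. By induction over the rules, a nonempty $U_i$ is connected and contains $v$.

\begin{lemma}\label{lem:cone}
There is a constant $\kappa>1$ such that $\E|U_i|\le\kappa^{J-i}$ for all $i<J$.
\end{lemma}
\begin{proof}
For $y$ with $\rho(y)\le1$, let $w_i(y)$ be the least integer $w\ge1$ with $\rho(y)\le t_{i+w}$. Let $W_i=\sum_{y\in U_i\setminus\{v\}}w_i(y)$. We prove that $1+\E W_i\le\kappa^{J-i}$ by downward induction on $i$.

Fix $i$ and write $t=t_i$. Let $I\subseteq(t,1]$ be a possibly empty interval of length at most $\eta t$. Call $y$ an \defn{$I$-target} if $y\in A_i(\Pi)$ and $\rho(y)\in(0,t_{i+1}]\cup I$. Put $\varphi(y)=e$ for $I$-targets and $\varphi(y)=\eta(t/\rho(y))^2$ for all other $y\in A_i(\Pi)$.

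Condition on the rings up to time $t$. A live vertex has not yet rung. So the values $\rho(y)$ for $y\in A_i(\Pi)$ are independent, each is at most $t$ with probability at most $\eta t$, and each has density at most $2$ on $(t,1]$. Hence the conditional expectation of $\varphi(y)$ is at most $5e\eta t+2\eta t\le16\eta t$. Define
\[
\zeta(I)=\ln\Big(1+\sum_S\prod_{y\in S\setminus\{v\}}\varphi(y)\Big),
\]
where $S$ ranges over the connected subsets of $A_i(\Pi)$ with $v\in S$ and $|S|\ge2$. By Lemma~\ref{lem:animals}, the sum over $S$ has expectation at most $\sum_{s\ge1}(176\eta)^s\le1$. Therefore $\E\zeta(I)\le1$.

If $y$ is not an $I$-target and $\rho(y)\le1$, then $\ln(1/\varphi(y))\le\ln(1/\eta)+2\eta w_i(y)\le7w_i(y)$. Consequently, for every connected $S\subseteq A_i(\Pi)$ that contains $v$ and has $\rho\le1$ on $S\setminus\{v\}$,
\begin{equation}\label{eq:targets}
\#\{I\text{-targets in }S\setminus\{v\}\}\le\zeta(I)+7\sum_{\substack{y\in S\setminus\{v\}\\ y\text{ not an $I$-target}}}w_i(y).
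\end{equation}

We now cover $U_i$ by sets to which~\eqref{eq:targets} applies. Let $T_0$ consist of $v$ and the vertices reachable from it through $\emptyset$-targets, or let it be empty if $v\notin A_i(\Pi)$. For each $h=i+d<J$ with $d\ge1$, split $(t_{i+1},t_{h+1}]$ into at most $(1+\eta)^{d+1}/\eta$ intervals $I$ of length at most $\eta t$. Let $T(h,I)$ consist of $U_h$ and the vertices reachable from it through $I$-targets.

These sets cover $U_i$. A vertex added by (U2) with $h>i$ lies in some $T(h,I)$. A vertex added with $h=i$ is a target for every $I$, and so it lies in each of these sets that contains $u$.

By~\eqref{eq:targets}, the set $T_0$ contributes at most $\zeta(\emptyset)$ to $W_i$. For $y\in U_h\setminus\{v\}$ we have $w_i(y)\le(1+d)w_h(y)$. So by~\eqref{eq:targets}, the set $T(h,I)\setminus U_h$ has at most $\zeta(I)+7(1+d)W_h$ vertices, and each of them has $w_i\le1+d$. Thus $T(h,I)$ contributes at most $8(1+d)^2(W_h+\zeta(I))$ to $W_i$.

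Choose a constant $\kappa_0\ge2$ with $8(1+d)^2(1+\eta)^{d+1}/\eta\le\kappa_0^d$ for all $d\ge1$, and put $\kappa=3\kappa_0$. Then
\[
1+\E W_i\le2+\sum_{d=1}^{J-1-i}\kappa_0^d\,(1+\E W_{i+d})\le2+\kappa^{J-i}\sum_{d\ge1}3^{-d}\le\kappa^{J-i}.\qedhere
\]
\end{proof}

\subsubsection*{Erasing a chain}

We next bound the number of skeletons that stay alive long enough to be chains. The plan is to remove the rings of such a skeleton, to mark its vertices at slightly earlier times, and to add rings in the region that had to be empty for it to survive. The marks let us recover the skeleton. The added rings pay for the cases in which it has many live neighbors.

Write the vertices of a skeleton $X$ also as $x_1,\dots,x_{2k}$. Fix \defn{levels} $0\le\lambda_1\le\dots\le\lambda_{2k}\le J$, which stand for the windows in which these vertices first ring. For the indices $s$ with $\lambda_s<J$, fix increasing times $\tau_s$, with $\tau_s$ in the interior of $I_{\lambda_s}$. Let $X_\tau$ be the set of the corresponding rings $(x_s,\tau_s)$.

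Let $\mu_p=\lambda_{2p-1}$ be the level of $a_p$, and put $\mu_0=\mu_1$. Let $j_1<\dots<j_g$ be the distinct values among $\mu_0,\dots,\mu_{k-1}$. The \defn{block} $B_r$ is the union of the pairs $\{a_p,b_p\}$ with $\mu_{p-1}=j_r$, and $\ell_r$ is the number of these pairs. Let $S_1=B_1$, and for $r>1$ let $S_r$ be $B_r$ together with the last pair of $B_{r-1}$. We will use three facts.
\begin{itemize}
\item Each $S_r$ is connected, and $\sum_r|S_r|\le4k$.
\item Every pair $\{a_p,b_p\}$ in $S_r$ has $\mu_p\ge j_r$.
\item Every $x_s\in B_r$ has $\lambda_s\ge j_r$.
\end{itemize}
We say that $X$ \defn{survives} in $\omega$ if $S_r\subseteq A_{j_r}(\omega)$ for all $r$. In a chain, both $a_p$ and $b_p$ are alive until $a_p$ first rings. So by the second fact, a chain with levels $\lambda$ survives in $\Pi$.

Suppose that $X$ survives in $\omega$. Define
\[
Y_r(i)=N[S_r]\cap A_i(\omega),\qquad\beta_m=\sum_r\eta\,t_{j_r-m}\,|Y_r(j_r-m)|.
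\]
The \defn{lag} of $X$ in $\omega$ is the least integer $m\ge1$ with $\beta_m\le2^mk$. It exists because the numbers $\beta_m$ are bounded. Given the lag $m$, put $i_r=j_r-m$ and
\[
\Phi=\bigcup_{r:\,i_r\ge0}Y_r(i_r+1)\times I_{i_r}.
\]
We say that $\Xi$ \defn{labels} $X$ if the following holds for every $r$: in the window $I_{i_r}$, each vertex of $B_r$ has exactly one mark, and no other vertex of $Y_r(i_r)$ has any.

Now fix $m\ge1$, and let $\Xi$ have rate $q=\eta2^{-m}$. An \defn{explanation} of $(\Pi,\Xi)$ is a pair $(X,F)$, where $X$ is a $k$-skeleton ending at $v$ and $F\subseteq\Pi$, such that with respect to
\[
\omega=(\Pi\setminus F)\cup X_\tau
\]
the skeleton $X$ survives and has lag $m$, the marks $\Xi$ label $X$, and $F\subseteq\Phi$.

We treat two cases at once. In the \emph{direct case} only direct skeletons are allowed, and we set $R=1$. In the \emph{general case} all skeletons are allowed, and we set $R=\prod_r\ell_r!$.

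\begin{lemma}\label{lem:decode}
For each vertex $x$, at most $4^kR$ explanations have $a_1=x$.
\end{lemma}
\begin{proof}
Suppose first that $B_r$ is known as a set. There are at most $4^{\ell_r}$ ways to say which of its vertices are $a$'s. Once the $a$'s are ordered, the partner of each $b$ is its first neighbor among them. This leaves at most $4^{\ell_r}\ell_r!$ arrangements of the block. In the direct case the order is forced. The first $a$ is the only one with exactly one neighbor among the $b$'s of the block, and we can delete that pair and repeat. So there are then at most $4^{\ell_r}$ arrangements.

We now reconstruct $X$ and $\omega$ in order of time from $\Pi$, $\Xi$ and $x$. The arrangements are the only choices we make. At time $t_{i_r}$ we know $A_{i_r}(\omega)$ and the earlier blocks. Start from $x$ if $r=1$, and from the last pair of $B_{r-1}$ otherwise. Since $\Xi$ labels $X$, the set reachable from there through vertices of $A_{i_r}(\omega)$ with a mark in $I_{i_r}$ is exactly $S_r$. This determines the set $B_r$, and we choose its arrangement. The rings of $X_\tau$ on $B_r$ occur after $t_{j_r}>t_{i_r}$, so they are known before they are needed.

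It remains to decide which rings $(y,t)\in\Pi$ belong to $F$. This can happen only if $t\in I_{i_r}$ and $y\in N[S_r]$ for some $r$. We claim that such a ring is in $F$ if and only if $y$ is alive in $\omega$ just before $t$. If it is in $F\subseteq\Phi$, then $y$ is alive until $t_{i_r+1}$. Conversely, if $y$ is alive and the ring is not in $F$, then it is active in $\omega$. It then kills a vertex of $S_r$ by time $t_{i_r+1}\le t_{j_r}$, which is impossible since $X$ survives.
\end{proof}

The processes $\Pi$ and $\omega$ may differ in many places, and the skeleton need not be alive in $\Pi$. However, every difference can be traced back to the skeleton, and this keeps its first vertex in the cone.

\begin{lemma}\label{lem:trace}
Every explanation of $(\Pi,\Xi)$ has $a_1\in U_{i_1}$.
\end{lemma}
\begin{proof}
For a vertex $w$, let $\sigma(w)$ be the first time at which $w$ is alive in exactly one of $\Pi$ and $\omega$, if there is such a time. Let $I_{h(w)}$ be the window containing it. Before $\sigma(w)$ the vertex is alive in both processes, so $w\in A_{h(w)}(\Pi)$. Call $w$ a \defn{witness}, with time $\sigma(w)$, if $w\in U_{h(w)}$. Call an index $r$ \defn{reached}, with time $t_{i_r}$, if $S_r$ meets $U_{i_r}$. We use the following observation.
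\begin{quote}
$(*)$ Let $w\in S_r$, and suppose that $w=v$ or that $N[w]$ meets $U_h$ for some $h\ge i_r$. Then either $w\in U_{i_r}$, or $w$ is a witness with time less than $t_{i_r}$.
\end{quote}
Indeed, $w$ has a mark by time $t_{i_r+1}$. So (U1) or (U2) puts $w$ in $U_i$ for every $i\le i_r$ with $w\in A_i(\Pi)$. Since $w\in A_{i_r}(\omega)$, either $w\in A_{i_r}(\Pi)$ or $\sigma(w)<t_{i_r}$. This proves $(*)$.

Applying $(*)$ to $v\in S_g$ shows that there is a witness or a reached index. Among all of these, choose one whose time is least.

Suppose that it is a witness $u$, with time $\sigma\in I_h$. Then $u\in U_h$, and some ring $(y,\sigma)$ with $y\in N[u]$ is active in exactly one of the two processes. There are three cases.
\begin{itemize}
\item The ring belongs to both processes. Then $\sigma(y)<\sigma$ and $\rho(y)\le t_{h+1}$. By (U2), $y$ is a witness with an earlier time.
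\item The ring belongs to $X_\tau$. Then $y\in B_r$ for some $r$ with $i_r<j_r\le h$. Applying $(*)$ to $y$ gives a witness or a reached index with time at most $t_{i_r}<\sigma$.
\item The ring belongs to $F$. Then $h=i_r$ and $y\in N[S_r]$ for some $r$. The ring is active in $\Pi$, so $y\in A_h(\Pi)$, and $y\in U_h$ by (U2). Applying $(*)$ to a vertex of $S_r\cap N[y]$ gives a witness or a reached index with time at most $t_{i_r}<\sigma$.
\end{itemize}
Each case contradicts our choice.

So we have chosen a reached index $r$, and no witness has time less than $t_{i_r}$. Since $S_r$ is connected, repeated use of $(*)$ gives $S_r\subseteq U_{i_r}$. If $r>1$, then the last pair of $B_{r-1}$ lies in $U_{i_r}\subseteq U_{i_{r-1}}$, so $r-1$ is reached with an earlier time. Hence $r=1$, and $a_1\in S_1\subseteq U_{i_1}$.
\end{proof}

\begin{lemma}\label{lem:survive}
There is a constant $K_0$ such that, in both cases and for all $k$, $\lambda$ and $\tau$,
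\[
\sum_X\Pr[X\text{ survives in }\Pi\cup X_\tau]\le K_0^{\,k+J}\,R\,\prod_{p=1}^kt_{\mu_{p-1}}^{-2},
\]
where the sum is over the allowed $k$-skeletons ending at $v$.
\end{lemma}
\begin{proof}
Fix $m$, and let $\mathcal E_X$ be the event that $X$ survives with lag $m$ in $\Pi\cup X_\tau$. We count explanations in two ways. By Lemmas~\ref{lem:decode} and~\ref{lem:trace}, there are at most $4^kR\,|U_{i_1}|$ of them. Since $i_1\ge-m$, Lemma~\ref{lem:cone} bounds their expected number by $4^kR\kappa^{J+m}$. On the other hand, by~\eqref{eq:mecke} their expected number equals
\[
\sum_X\E\Big[\mathbf 1_{\mathcal E_X}\,\mathbf 1[\Xi\text{ labels }X]\;e^{|\Phi|}\Big].
\]
Here labeling and $\Phi$ now refer to $\omega=\Pi\cup X_\tau$, and $|\Phi|$ is the total length of $\Phi$. We bound the last two factors from below on the event $\mathcal E_X$.

First, the windows $I_{i_r}$ are disjoint, and $q\beta_m\le k$. So, given $\Pi$, the marks label $X$ with probability
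\[
e^{-q\beta_m}\prod_r(q\eta t_{i_r})^{2\ell_r}\ge e^{-k}\,(\eta^24^{-m})^{2k}\prod_{p=1}^kt_{\mu_{p-1}}^2 .
\]

Second, we claim that $|\Phi|\ge(2^{m-2}-1)k$. This is trivial for $m=1$. For $m\ge2$, the minimality of the lag gives
\[
\sum_r\eta t_{i_r}|Y_r(i_r+1)|=\frac{\beta_{m-1}}{1+\eta}\ge2^{m-2}k.
\]
The terms with $i_r\ge0$ add up to $|\Phi|$. The others have $t_{i_r}\le1/\Delta$ and $|Y_r(i_r+1)|\le\Delta|S_r|$, so they add up to at most $4\eta k\le k$. The claim follows.

Comparing the two counts, and using $\kappa^m\le\kappa^{mk}$, we obtain
\[
\sum_X\Pr[\mathcal E_X]\le\kappa^JR\,u_m^k\prod_{p=1}^kt_{\mu_{p-1}}^{-2},\qquad\text{where }u_m=4e^2\eta^{-4}(16\kappa)^me^{-2^{m-2}}.
\]
Finally, $\sum_mu_m^k\le(\sum_mu_m)^k$, and $\sum_mu_m$ is a finite constant.
\end{proof}

\subsubsection*{Every vertex is decided quickly}

Lemma~\ref{lem:survive} leaves the order of the rings within each window unused. That order supplies the factorial decay.

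\begin{lemma}\label{lem:count}
There is a constant $K$ such that for every $k\ge1$, the expected number of direct $k$-chains ending at $v$ is at most $\Delta^K(K\ln\Delta/k)^{2k}$. The expected number of all $k$-chains ending at $v$ is at most $\Delta^K(K\ln\Delta/k)^k$.
\end{lemma}
\begin{proof}
Fix the levels $\lambda$, and let $n_j$ be the number of indices $s$ with $\lambda_s=j$. If $X$ is a chain with these levels, then $X$ survives in $\Pi$, and $X_\tau\subseteq\Pi$ for some $\tau$ as above. Moreover, its last $n_J$ vertices have no ring in $\Pi$ and first ring in the prescribed order. Given $\Pi$, that order has probability $1/n_J!$. The possible vectors $\tau$ form a set of volume $\prod_{j<J}(\eta t_j)^{n_j}/n_j!$. By~\eqref{eq:mecke} and Lemma~\ref{lem:survive}, the expected number of chains with levels $\lambda$ is therefore at most
\[
K_0^{\,k+J}\cdot\frac RQ\cdot\prod_{p=1}^k\frac{t_{\lambda_{2p-1}}t_{\lambda_{2p}}}{t_{\mu_{p-1}}^2},\qquad\text{where }Q=\prod_{j=0}^Jn_j!.
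\]
Put $\mu_{k+1}=J$. The $p$th factor of the product is at most $(t_{\mu_{p+1}}/t_{\mu_{p-1}})^2$. These bounds telescope to at most $t_0^{-4}=(1+\eta)^{4J}$. By the multinomial theorem,
\[
Q\ge\frac{(2k)!}{(J+1)^{2k}}\ge\left(\frac{2k}{e(J+1)}\right)^{2k}.
\]
There are at most $2^{2k+J}$ choices of $\lambda$, and $J=O(\log\Delta)$. This proves the direct case, in which $R=1$.

In the general case, at least $\ell_r-1$ of the vertices $a_p$ have level $j_r$, and so do the $b$'s between them. Thus $2\ell_r\le n_{j_r}+3$, and
\[
(\ell_r!)^2\le(n_{j_r}+3)!\le48\cdot2^{n_{j_r}}\,n_{j_r}!.
\]
Hence $R^2\le48^{J+1}4^kQ$, so that $R/Q\le7^{J+1}2^kQ^{-1/2}$. The second bound follows.
\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for every graph of maximum degree at most $\Delta$, every vertex $v$ and every integer $k\ge1$,
\[
\Pr[D(v)>k]\le\left(\frac{C\ln\Delta}{k}\right)^{2k}.
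\]
\end{theorem}
\begin{proof}
The claim is trivial for $k\le\ln\Delta$. Otherwise, at most $\Delta^3$ vertices lie within distance $2$ of $v$. By Lemmas~\ref{lem:chain} and~\ref{lem:count}, the probability is at most $\Delta^{K+3}(K\ln\Delta/k)^{2k}$, and $\Delta^{K+3}\le e^{(K+3)k}$.
\end{proof}

\begin{corollary}\label{cor:global}
\begin{enumerate}
\item[(a)] For each vertex $v$ and each $\varepsilon\in(0,1)$, with probability at least $1-\varepsilon$,
\[
D(v)=O\!\left(\log\Delta+\frac{\log(1/\varepsilon)}{\log\big(2+\log(1/\varepsilon)/\log\Delta\big)}\right).
\]
\item[(b)] For $\Delta\le n$, the dependence length is $O\big(\log n/\log(2+\log n/\log\Delta)\big)$ w.h.p.
\item[(c)] If $\Delta=n^{o(1)}$, then the dependence length is at most $(\frac12+o(1))\ln n/\ln(\ln n/\ln\Delta)$ with probability $1-o(1)$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), let $x=\ln(1/\varepsilon)/\ln\Delta$ and $k=\lceil C'(1+x/\ln(2+x))\ln\Delta\rceil$. If the constant $C'$ is large enough, then $k/(C\ln\Delta)\ge\sqrt{2+x}$. The bound of Theorem~\ref{thm:main} is then at most $(2+x)^{-k}\le\varepsilon$.

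For (b), take $\varepsilon=n^{-c-1}$ and apply a union bound over the vertices.

For (c), let $x=\ln n/\ln\Delta$, which tends to infinity. For any fixed $\theta>1$, take $k=\lceil\theta\ln n/(2\ln x)\rceil$. Then $k/(C\ln\Delta)=x^{1-o(1)}$, so the bound of Theorem~\ref{thm:main} is $n^{-\theta+o(1)}$. A union bound finishes the proof.
\end{proof}

\section{Achieving polynomial work at every vertex}\label{sec:query}

Algorithm~\ref{alg:query} decides whether one vertex belongs to $M$ without computing the whole set~\cite{NO,YYI}. It does not cache any results, so repeated calls on the same vertex are counted separately. Its \defn{recursion depth} is the largest number of calls that are on the stack at one time.

\begin{algorithm}
\caption{Recursive greedy MIS}\label{alg:query}
\begin{algorithmic}[1]
\Procedure{In-MIS}{$u$}
\For{each neighbor $w$ of $u$ that precedes $u$, in the order $\pi$}
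\If{\Call{In-MIS}{$w$}} \Return false \EndIf
\EndFor
\State \Return true
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:query}
There is an absolute constant $C$ such that for every graph of maximum degree at most $\Delta$ and every vertex $v$, running Algorithm~\ref{alg:query} from $v$ makes at most $\Delta^C$ calls in expectation. For every $k\ge1$, its recursion depth is at least $2k$ with probability at most $(C\ln\Delta/k)^k$.
\end{theorem}
\begin{proof}
Each call is identified by its stack. This is an increasing path $(y_1,\dots,y_L)$ with $y_L=v$, in which no neighbor of $y_{s+1}$ in $M$ precedes $y_s$. Suppose that $L\ge2$. Let $b_1,\dots,b_k$ be the vertices of the path outside $M$, in order, and let $a_1,\dots,a_k$ be their inhibitors. No two consecutive vertices of the path are in $M$, so $k\ge\lfloor L/2\rfloor$ and $b_k\in N[v]$.

If the vertex just before $b_p$ on the path is in $M$, then it is $a_p$. Otherwise it is $b_{p-1}$, and $a_p$ comes after it in $\pi$. In either case, for $p>1$ the vertex $b_{p-1}$ precedes $a_p$ and is adjacent to $a_p$ or $b_p$. So $(a_1,b_1,\dots,a_k,b_k)$ is a $k$-chain.

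The path is determined by this chain and by the set of $a_p$ that lie on the path. By Lemma~\ref{lem:count} and the inequality $k^k\ge k!$, the expected number of calls is at most
\[
1+(\Delta+1)\Delta^K\sum_{k\ge1}\left(\frac{2K\ln\Delta}k\right)^k\le1+(\Delta+1)\Delta^{3K}.
\]

A stack of $2k$ calls gives a chain with at least $k$ pairs, and its last $k$ pairs form a $k$-chain ending in $N[v]$. The depth bound now follows from Lemma~\ref{lem:count}, as in the proof of Theorem~\ref{thm:main}.
\end{proof}

By the calculation in Corollary~\ref{cor:global}, w.h.p.\ the recursion depth is $O\big(\log n/\log(2+\log n/\log\Delta)\big)$ from all starting vertices simultaneously.

\section{Maximal Matching}

Greedy matching with a random order on the edges is greedy MIS on the line graph, step for step and call for call. The line graph has maximum degree at most $2\Delta-2$ and at most $n\Delta/2$ vertices. This gives the following.

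\begin{corollary}
Theorem~\ref{thm:main}, Corollary~\ref{cor:global} and Theorem~\ref{thm:query} hold for greedy maximal matching, with a fixed edge in place of the vertex $v$.
\end{corollary}

We now show that the bounds on the number of steps and on the recursion depth are tight. The construction uses layers of geometrically changing size, in the spirit of the $\Omega(\log n)$ example of FN.

\begin{lemma}\label{lem:lower}
There is a constant $c>0$ such that for every $\Delta\ge2$ and every integer $k\ge\ln\Delta$, there is a graph $H$ with the following properties. It has at most $4k\Delta^2$ vertices and at most $4k\Delta^2$ edges. Both $H$ and its line graph have maximum degree at most $\Delta$. With probability at least $(c\ln\Delta/k)^{2k}$, a certain fixed edge of $H$ survives $k$ steps of parallel greedy matching and has recursion depth more than $2k$.
\end{lemma}
\begin{proof}
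Let $d=\max\{1,\lfloor\Delta/4\rfloor\}$ and $\gamma=d^{1/(2k)}$. Take layers $L_1,\dots,L_{2k+2}$, where $L_i$ has $s_i=\lceil\gamma^{2k+1-i}\rceil$ vertices, and join consecutive layers completely. The sizes decrease from $s_1=d$ to $s_{2k+1}=s_{2k+2}=1$. The bounds on size and degree follow. (For $d=1$ the graph is a path.) The fixed edge is the one between the last two layers.

Fix $y_1\in L_1$, and consider a path $y_1,\dots,y_{2k+2}$ with $y_i\in L_i$ and edges $f_i=y_iy_{i+1}$. For $1\le i\le2k+1$, let $E_i$ be the set of edges at $y_i$, other than $f_{i-1}$ if $i>1$. These sets are disjoint, and they contain every edge that touches the path. Call the path \defn{slow} if for every $i$, the edge $f_i$ is the earliest in $E_i\cup\dots\cup E_{2k+1}$.

On a slow path, the only earlier edge adjacent to $f_i$ is $f_{i-1}$. So $f_1,f_3,\dots,f_{2k+1}$ are all in the matching. The edge $f_{2p}$ is deleted only when $f_{2p-1}$ or $f_{2p+1}$ is accepted, and $f_{2p+1}$ cannot be accepted while $f_{2p}$ remains. Hence $f_{2p+1}$ is accepted in a later step than $f_{2p-1}$, and $f_{2k+1}$ survives $k$ steps. Also, the recursive algorithm at $f_i$ calls $f_{i-1}$, so its depth from $f_{2k+1}$ is $2k+1$.

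At most one path from $y_1$ is slow, and the sizes $|E_i|$ do not depend on the path. So a slow path exists with probability
\[
\prod_{i=1}^{2k+1}\frac{s_{i+1}}{|E_i|+\dots+|E_{2k+1}|}.
\]
For $d=1$ this is $1/(2k+1)!$, which suffices because then $\Delta<8$. For $d\ge2$, we have $|E_i|\le4\gamma^{2k+2-i}$ and $s_{i+1}\ge\gamma^{2k-i}$. Since $\ln\gamma\le1/2$, each factor is at least
\[
\frac{1-1/\gamma}{4\gamma^2}\ge\frac{\ln\gamma}{8e}\ge\frac{\ln d}{44k}.
\]
Finally, $\ln d=\Omega(\ln\Delta)$, and the one extra factor is at least $2^{-O(k)}$.
\end{proof}

Applied to the line graph of $H$, the lemma shows that Theorem~\ref{thm:main} is optimal up to the value of $C$.

\begin{theorem}\label{thm:tight}
For both MIS and MM, and for all $2\le\Delta\le n$, the largest dependence length over graphs with $n$ vertices and maximum degree at most $\Delta$ is
\[
\Theta\!\left(\frac{\log n}{\log(2+\log n/\log\Delta)}\right)
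\]
w.h.p. The same holds for the maximum recursion depth. If $\Delta=n^{o(1)}$, then the largest dependence length is $(\frac12+o(1))\ln n/\ln(\ln n/\ln\Delta)$ with probability $1-o(1)$.
\end{theorem}
\begin{proof}
Only the lower bounds remain, and we may assume that $n$ is large. Fix $\theta\in(0,1)$. Let $x=\ln n/\ln\Delta$ and $k=\lfloor\theta\ln n/(2\ln x)\rfloor$. Suppose first that $x\ge x_0$, where $x_0$ is a large constant depending on $\theta$. Then
\[
k\ge\ln\Delta,\qquad\frac{k}{c\ln\Delta}\le x,\qquad\Delta^2\le n^{(1-\theta)/2}.
\]
So the event in Lemma~\ref{lem:lower} has probability at least $x^{-2k}\ge n^{-\theta}$. Take $\lfloor n/(4k\Delta^2)\rfloor\ge n^{(1+\theta)/2-o(1)}$ disjoint copies of $H$ for MM, or of its line graph for MIS, and pad with isolated vertices. The orders on different copies are independent. Hence, with probability $1-\exp(-n^{\Omega(1)})$, some copy needs more than $k$ steps and has recursion depth more than $2k$.

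Letting $\theta$ tend to $1$ gives the claim for $\Delta=n^{o(1)}$. Taking $\theta=1/2$ gives the $\Omega$-bound when $x\ge x_0$. When $x<x_0$, the same construction with degree bound $\lfloor n^{1/x_0}\rfloor$ gives $\Omega(\log n)$.
\end{proof}

\section{Conclusion}

We have determined, up to a constant in the base, the largest possible probability that a given vertex survives $k$ steps of parallel greedy MIS or MM. This gives the worst-case dependence length for all $n$ and $\Delta$. The same count of chains shows that the recursive algorithm does expected work polynomial in $\Delta$ from every vertex of every graph.

Two constants remain open. We do not determine the leading constant of the dependence length when $\Delta$ is a fixed power of $n$. Also, our exponent in Theorem~\ref{thm:query} is large, while the best lower bound we know on it is $2$~\cite{KMNT}.

\begin{thebibliography}{99}

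\bibitem{BFS} G.~E. Blelloch, J.~T. Fineman, and J.~Shun. Greedy sequential maximal independent set and matching are parallel on average. In \emph{SPAA}, 2012. arXiv:1202.3205.

\bibitem{CF} N.~Calkin and A.~Frieze. Probabilistic analysis of a parallel algorithm for finding maximal independent sets. \emph{Random Structures \& Algorithms}, 1, 1990.

\bibitem{CFK} N.~Calkin, A.~Frieze, and L.~Ku\v{c}era. On the expected performance of a parallel algorithm for finding maximal independent subsets of a random graph. \emph{Random Structures \& Algorithms}, 3, 1992.

\bibitem{CRT} D.~Coppersmith, P.~Raghavan, and M.~Tompa. Parallel graph algorithms that are efficient on average. \emph{Information and Computation}, 81, 1989.

\bibitem{DMM} M.~Dalirrooyfard, K.~Makarychev, and S.~Mitrovi\'c. A simple average-case analysis of recursive randomized greedy MIS. arXiv:2604.01462, 2026.

\bibitem{DMMR} M.~Dalirrooyfard, K.~Makarychev, S.~Mitrovi\'c, and S.~Ramachandran. Randomized greedy MIS is fast at every node of a tree. arXiv:2611.10215, 2026.

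\bibitem{FN} M.~Fischer and A.~Noever. Tight analysis of parallel randomized greedy MIS. In \emph{SODA}, 2018. arXiv:1707.05124.

\bibitem{Gha16} M.~Ghaffari. An improved distributed algorithm for maximal independent set. In \emph{SODA}, 2016.

\bibitem{Gha22} M.~Ghaffari. Local computation of maximal independent set. In \emph{FOCS}, 2022.

\bibitem{Grimmett} G.~Grimmett. \emph{Percolation}. Second edition, Springer, 1999.

\bibitem{KMNT} M.~Kapralov, S.~Mitrovi\'c, A.~Norouzi-Fard, and J.~Tardos. Space efficient approximation to maximum matching size from uniform edge samples. In \emph{SODA}, 2020.

\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem{Luby} M.~Luby. A simple parallel algorithm for the maximal independent set problem. \emph{SIAM Journal on Computing}, 15, 1986.

\bibitem{MS} S.~Mitrovi\'c and W.-H. Sheu. Tight query depth of recursive randomized greedy MIS. arXiv:2611.29854, 2026.

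\bibitem{NO} H.~N. Nguyen and K.~Onak. Constant-time approximation algorithms via local improvements. In \emph{FOCS}, 2008.

\bibitem{YYI} Y.~Yoshida, M.~Yamamoto, and H.~Ito. An improved constant-time approximation algorithm for maximum matchings. In \emph{STOC}, 2009.

\end{thebibliography}

\end{document}
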